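\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bmm}{\bm{m}}
\newcommand{\bB}{\bm{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MI}{\mathrm{MI}}
\newcommand{\Tr}{\mathrm{Tr}}
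\newcommand{\Law}{\mathrm{Law}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\plim}{p-lim}

\title{Simulated annealing reaches the algorithmic threshold\\ of spherical spin glasses with a continuous transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study simulated annealing for mixed $p$-spin spherical spin glasses: Langevin dynamics started from the uniform distribution, with an inverse temperature that changes at a small speed $v$ independent of the dimension $N$. For every mixture $\xi$ such that $(1-q)^2\xi''(q)$ has negative derivative on $[0,1)$, we determine the energy and the entropy of the process at all temperatures, in the limit $N\to\infty$ followed by $v\to0$. As the temperature vanishes, the energy tends to the algorithmic threshold $\int_0^1\sqrt{\xi''(q)}\,\de q$.

This class contains all models with full replica symmetry breaking and no external field. For these, annealing finds near-ground states in a time independent of $N$, and stays within relative entropy $\eps N$ of the Gibbs measure throughout the spin glass phase. The proof reduces the dynamics to approximate message passing by time discretization, and then bounds the entropy of the metastable states that it can reach.
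\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Simulated annealing \cite{KGV83} maximizes a function $H$ by running a local Markov process that is reversible for $e^{\beta H}$, while slowly increasing $\beta$. The method was inspired by spin glasses, yet little has been proved about its performance on them. General convergence results \cite{HKS89} need a time exponential in the height of the energy barriers.

A standard test case is the centered Gaussian function on the sphere of radius $\sqrt N$ in $\R^N$ with covariance
\[
\E H(\bx)H(\by)=N\xi(\bx\cdot\by/N),\qquad \xi(q)=\sum_{p=2}^P\gamma_p^2q^p .
\]
Subag \cite{Sub21} designed an algorithm that follows top eigenvectors of the Hessian and reaches the energy per coordinate
\[
\ALG=\int_0^1\sqrt{\xi''(q)}\,\de q .
\]
No algorithm that is dimension-free Lipschitz in the disorder does better \cite{HS25,HS23}. The threshold $\ALG$ equals the limiting maximum $\OPT$ exactly when $(\xi'')^{-1/2}$ is concave, the case known as full replica symmetry breaking (RSB).

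Physicists have predicted since the 1990s that, with full RSB, the energy of ordinary thermal dynamics also approaches its equilibrium value \cite{CK94,FM94,BCKM98}. Hence annealing should find near-ground states without being told anything about the model. To our knowledge, this has not been proved for any full RSB model other than the quadratic one, which is an eigenvalue problem. More generally, no genuine mixture was known for which annealing reaches $\ALG$. We prove the prediction on annealing for all full RSB spherical models without external field. We also show that annealing reaches $\ALG$ on a larger, open set of mixtures.

\subsection{From the dynamics to thermodynamics}

Celentano, Cheng and Montanari \cite{CCM21} analyze high-dimensional flows by discretizing time and rewriting the discrete iteration as approximate message passing (AMP). They then apply state evolution and remove the discretization. They use this to derive dynamical mean field equations on bounded time intervals. In our model such equations are known \cite{BDG06}, and the difficulty lies in their behavior at long times.

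We use another feature of the reduction: it places \emph{all} first order methods in one limiting space. We can therefore stop the annealing process and continue it in ways that the process itself never would, for example on a larger sphere or in an external field. Each continuation obeys the second law of thermodynamics. A suitable combination of the resulting inequalities determines the energy, without solving the mean field equations.

\subsection{Technical contributions}

\begin{description}
\item[The annealing curve.] We compute the energy and entropy of slow annealing at every temperature (Theorem \ref{thm:main}). The schedule need not be monotone, so there is no hysteresis.
\item[Optimality.] Annealing reaches $\ALG$. With full RSB it reaches $\OPT$ and tracks the Gibbs measure in normalized relative entropy (Corollary \ref{cor:frsb}).
\item[An algorithmic free energy.] We prove a sharp upper bound on the free energy of any distribution produced by a first order method in bounded time (Proposition \ref{prop:upper}).
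\item[A linear deficit inequality.] For nearly stationary distributions of this kind, the loss in energy is at most a constant times the loss in free energy (Proposition \ref{prop:deficit}). This is the main new step.
\end{description}

Section \ref{sec:related} reviews earlier work. Section \ref{sec:main} states the theorem and Section \ref{sec:app} derives its consequences. The proof is in Section \ref{sec:proof}, with auxiliary lemmas proved in the appendix.

\section{Related work}\label{sec:related}

The mean field equations for spherical Langevin dynamics were derived in \cite{CHS93,CK93} and proved in \cite{BDG06}. Their long-time behavior was analyzed rigorously for the quadratic model \cite{BDG01} and at high temperature \cite{DGM07}. Non-sharp bounds on the energy appear in \cite{BGJ20}. For mixtures, the asymptotic energy is still under study in physics \cite{FFR20,LCLR26}.

Two rigorous results are closest to ours. Sellke \cite{Sel24} proved that, for \emph{pure} models $\xi(q)=q^p$, Langevin dynamics reaches $\ALG$ in the low temperature limit. His argument uses the fact that the energy of a homogeneous function determines its radial derivative. As he explains, for mixtures it gives upper and lower bounds that do not match. Huang, Mohanty, Rajaraman and Wu \cite{HMRW24} proved that annealing samples from the Gibbs measure in total variation when $\beta^2\xi''(q)(1-q)^2<1$ on $[0,1)$. In our setting this is the replica symmetric phase $\beta<\beta_c$. We use a weaker notion of approximation, and our results concern $\beta>\beta_c$.

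Several ingredients of the proof have precedents.
\begin{itemize}
\item The reduction to AMP is from \cite{CMW20,CCM21}, and we use the state evolution theorem of \cite{AMS21}. Our limiting space is a version of the space of trees in \cite{JP24}.
\item Small entropy production implies the fluctuation-dissipation relation \cite{CDK97}. Small Fisher information was used as a substitute for mixing in \cite{LMRRW24}.
\item The description of slow dynamics by marginal Thouless--Anderson--Palmer (TAP) states is due to \cite{CK93,Bir99}.
\item The two parts of Lemma \ref{lem:geom} are first order versions of the hardness results in \cite{HS25} and \cite{HS25b}.
\item Lemma \ref{lem:band} uses Subag's method of many nearly orthogonal replicas \cite{Sub24}.
\item Counting metastable states by weighting them at a second temperature goes back to Monasson \cite{Mon95}.
\end{itemize}

\paragraph{Notational conventions.} Bold letters denote vectors in $\R^N$. We write $\ip{\bx}{\by}_N=\bx\cdot\by/N$, and $\|\cdot\|_N$ for the associated norm. The Euclidean norm is $|\cdot|$. The sphere $\Sph(r)=\{\|\bx\|_N^2=r\}$ carries the uniform probability measure $\sigma_r$ and the gradient $\nabla_{\rm sp}$. Mutual information is denoted by $\MI$, and limits in probability by $\plim$. Constants $C$ do not depend on $N$ and may change between lines.

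\section{Main results}\label{sec:main}

\subsection{Setting}

Let $H(\bx)=\sum_{p=2}^P\gamma_pN^{-(p-1)/2}\ip{\bm G^{(p)}}{\bx^{\otimes p}}$, where the tensors $\bm G^{(p)}$ have independent standard Gaussian entries. The theorem concerns $\Sph(1)$, but the proof also uses other radii. A \emph{schedule} is a deterministic Lipschitz function $t\mapsto\beta_t\ge0$. Langevin dynamics on $\Sph(r)$ is
\begin{equation}\label{eq:sde}
\de\bx_t=\Big(\nabla_{\rm sp}U_t(\bx_t)-\frac{N-1}{rN}\bx_t\Big)\de t+\sqrt2\,\bm P^\perp_{\bx_t}\de\bB_t,\qquad U_t=\beta_tH .
\end{equation}
Here $\bB$ is a standard Brownian motion independent of $H$, and $\bm P_{\bx}^\perp$ projects orthogonally to $\bx$. At constant $\beta$, the process is reversible for $\pi_\beta\propto e^{\beta H}\sigma_r$.

For a random $\bx\in\Sph(r)$ and another random variable $\by$, define the entropy
\[
S_N(\bx\mid\by)=\tfrac12\log r-\tfrac1N\E\,\KL\big(\Law(\bx\mid H,\by)\,\|\,\sigma_r\big).
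\]
We write $S_N(\bx)$ when we condition on $H$ only. The free energy and the Fisher information are
\[
\Phi_N(\bx;\beta)=\frac\beta N\E H(\bx)+S_N(\bx),\qquad
I_N(\bx;\beta)=\frac1N\E\Big|\nabla_{\rm sp}\log\frac{\de\Law(\bx\mid H)}{\de\pi_\beta}(\bx)\Big|^2 .
\]

\subsection{The marginal branch}

Call the pair $(\xi,r)$ \emph{admissible} if
\[
(r-q)\,\xi'''(q)<2\xi''(q)\qquad\text{for all }q\in[0,r].
\]
Then $\xi''(0)>0$, and $(r-q)\sqrt{\xi''(q)}$ has negative derivative on $[0,r]$. Set $\beta_c=1/(r\sqrt{\xi''(0)})$. For $\beta\le\beta_c$ let $q_\beta=0$. For $\beta>\beta_c$ let $q_\beta\in(0,r)$ be the unique solution of
\begin{equation}\label{eq:marg}
\beta\,(r-q)\sqrt{\xi''(q)}=1 .
\end{equation}
Define
\[
A(q)=\int_0^q\sqrt{\xi''(u)}\,\de u,\qquad \xi_q(u)=\xi(q+u)-\xi(q)-\xi'(q)u .
\]
Note that $\xi_q$ is again a mixture. With $q=q_\beta$, put
\begin{equation}\label{eq:star}
e_*(\beta)=A(q)+\beta\,\xi_q(r-q),\qquad
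\Phi_*(\beta)=\beta A(q)+\frac{\beta^2}2\xi_q(r-q)+\frac12\log(r-q).
\end{equation}
The partial derivative of the last expression in $q$ vanishes under \eqref{eq:marg}. Hence $\Phi_*'=e_*$, and $\Phi_*(0)=\frac12\log r$. Also $e_*(\beta)\to A(r)$ as $\beta\to\infty$. We write $\Phi_*(\beta;r)$ when the radius matters.

\subsection{Statement of main results}

\begin{assumption}\label{ass}
The pair $(\xi,1)$ is admissible: $(1-q)\xi'''(q)<2\xi''(q)$ on $[0,1]$.
\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, for every $V<\infty$ and $\eps>0$ there is $v_0>0$ with the following property. Consider any schedule with
\[
\beta_0=0,\qquad|\dot\beta_t|\le v_0,\qquad\int_0^\infty|\dot\beta_t|\,\de t\le V .
\]
Let $\bx_t$ solve \eqref{eq:sde} on $\Sph(1)$, with $\bx_0$ uniform and independent of $H$. Then for every fixed $t\ge0$ the limit $e(t)=\plim_{N\to\infty}H(\bx_t)/N$ exists, and
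\[
|e(t)-e_*(\beta_t)|\le\eps,\qquad
\limsup_{N\to\infty}\big|\Phi_N(\bx_t;\beta_t)-\Phi_*(\beta_t)\big|\le\eps .
\]
In particular, for the linear schedule $\beta_t=vt$,
\begin{equation}\label{eq:alg}
\lim_{\beta\to\infty}\ \lim_{v\to0}\ \plim_{N\to\infty}\frac{H(\bx_{\beta/v})}N=\ALG .
\end{equation}
\end{theorem}

\begin{remark}
By the proof of Lemma \ref{lem:flow}, the statement on the energy also holds for an Euler scheme with a small step independent of $N$. Thus $\ALG-\eps$ is reached with a number of gradient evaluations that depends only on $\xi$ and $\eps$.
\end{remark}

\begin{remark}
The proof uses compactness and gives no explicit $v_0$. It does not treat a sudden quench, Ising spins, or mixtures that violate Assumption \ref{ass}.
\end{remark}

\subsection{Interpretation of the annealing curve}\label{sec:interp}

This subsection is heuristic. A slowly driven process is nearly stationary at most times. It then fluctuates around a center $\bmm$ that is nearly a critical point, with $\|\bmm\|_N^2=q_\beta$. Assumption \ref{ass} ensures that $q_\beta$ grows continuously from zero. The energy of the center is $A(q_\beta)-\Delta$ for some $\Delta\ge0$. Writing $N\Sigma$ for the entropy of the center given $H$, one expects
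\[
e=e_*-\Delta,\qquad K:=\Phi_*-\Phi=\beta\Delta-\Sigma .
\]
The second law gives $\de K\le\Delta\,\de\beta$. This does not yet force $\Delta=0$, since the process could move to worse centers that are more numerous.

To exclude this, we place the same centers inside a slightly larger sphere. There they are the centers of metastable states at an inverse temperature $\beta_+<\beta$. These hotter states are still distinguishable from each other, so they carry the same entropy $\Sigma$. Their free energy cannot exceed $\Phi_*(\beta_+)$, which gives $\Sigma\le\beta_+\Delta$. Hence $\Delta\le K/(\beta-\beta_+)$, and Gronwall's inequality gives $K=\Delta=0$.

\section{Applications}\label{sec:app}

\subsection{Full replica symmetry breaking}

\begin{corollary}\label{cor:frsb}
Suppose that $\chi=(\xi'')^{-1/2}$ is concave on $(0,1]$. Then Assumption \ref{ass} holds, and the limit in \eqref{eq:alg} equals $\OPT=\plim_N\max_{\Sph(1)}H/N$. Moreover, for the schedules of Theorem \ref{thm:main} and every $t$,
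\[
\limsup_{N\to\infty}\frac1N\E\,\KL\big(\Law(\bx_t\mid H)\,\|\,\pi_{\beta_t}\big)\le\eps .
\]
\end{corollary}

\begin{proof}
A concave function on $(0,1]$ is bounded above, so $\xi''(0)>0$. Concavity gives $\chi(q)+(1-q)\chi'(q)\ge\chi(1)>0$. Multiplying by $2\xi''(q)^{3/2}$ gives Assumption \ref{ass}. The equality $\OPT=\ALG$ for concave $\chi$ is proved in \cite{CS17}; see also \cite{Sub21}.

The Crisanti--Sommers formula \cite{Tal06,Che13} states that
\[
\lim_N\frac1N\E\log\int e^{\beta H}\de\sigma_1
=\inf\ \frac12\Big\{\beta^2\int_0^1\xi''(u)\hat\zeta(u)\,\de u+\int_0^{\hat q}\frac{\de u}{\hat\zeta(u)}+\log(1-\hat q)\Big\}.
\]
Here $\hat\zeta(u)=\int_u^1\zeta$, and the infimum is over distribution functions $\zeta$ on $[0,1]$ with $\zeta(\hat q)=1$ for some $\hat q<1$. Take $\hat q=q_\beta$, with $\zeta=-\chi'/\beta$ on $[0,q_\beta)$ and $\zeta=1$ afterwards. This is nondecreasing by concavity and Assumption \ref{ass}. It gives $\hat\zeta=\chi/\beta$ on $[0,q_\beta)$ and the value $\Phi_*(\beta)$. The relative entropy in the statement equals $N^{-1}\E\log\int e^{\beta_tH}\de\sigma_1-\Phi_N(\bx_t;\beta_t)$, so Theorem \ref{thm:main} applies.
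\end{proof}

\subsection{Mixtures with an algorithmic gap}

For $\xi(q)=q^2+\gamma q^4$, full RSB holds when $\gamma\le1/12$, while Assumption \ref{ass} holds when $\gamma<4/3$. For $\xi(q)=q^2+\gamma q^3$ with $\gamma>0$, full RSB never holds, while Assumption \ref{ass} holds when $\gamma<2/3$. Thus the theorem covers many models with $\ALG<\OPT$. In these, annealing falls out of equilibrium but still attains the best energy available to Lipschitz algorithms \cite{HS25,HS23}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Proof outline}

\begin{enumerate}
\item[I.] We represent the limit of every first order method in a single Hilbert space.
\item[II.] We show that a nearly stationary state has a nearly critical center of squared norm $q_\beta$.
\item[III.] By heating slowly, we show that no state has free energy above $\Phi_*$.
\item[IV.] We prove the deficit inequality suggested in Section \ref{sec:interp}.
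\item[V.] We conclude by Gronwall's inequality.
\end{enumerate}

Two standard facts are used throughout. First, let $M_N$ be one plus the largest injective norm of the tensors $N^{-1/2}\bm G^{(p)}$. A net argument and Gaussian concentration show that $M_N\le C$ with probability tending to one, and that $\sup_N\E e^{sM_N}<\infty$ for every $s$. On any bounded set for $\|\cdot\|_N$,
\begin{equation}\label{eq:smooth}
|H|/N+\|\nabla H\|_N+\|\nabla^2H\|_{\rm op}\le CM_N .
\end{equation}

Second, consider \eqref{eq:sde} with a smooth potential $U_t$ that is Lipschitz in $t$. Suppose that $U_t$ is determined by $H$ and a variable $\by$ known at the initial time. The Fokker--Planck equation for the conditional density $\rho_t$ gives the entropy balance
\begin{equation}\label{eq:balance}
\frac{\de}{\de t}\Big\{\frac{\E U_t(\bx_t)}N+S_N(\bx_t\mid\by)\Big\}
=\frac{\E\,\partial_tU_t(\bx_t)}N+\frac1N\E\big|\nabla_{\rm sp}(\log\rho_t-U_t)(\bx_t)\big|^2 .
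\end{equation}
It can be integrated from any initial law with finite entropy. For $U_t=\beta_tH$ it reads $\frac{\de}{\de t}\Phi_N=\dot\beta_t\,\E H(\bx_t)/N+I_N$.

\subsection{Part I: The limiting space}

Let $\cH_0=L^2(\R_+)$. Given $\cH_k$, let $\cH_{k+1}$ be the orthogonal sum of $\cH_0$ and the closed span of the vectors
\[
Z(x)=\big(\sqrt p\,\gamma_p\,x^{\otimes(p-1)}\big)_{2\le p\le P},\qquad x\in\cH_k .
\]
The inclusion $\cH_0\subset\cH_1$ induces inclusions $\cH_k\subset\cH_{k+1}$. Let $\cH$ be the completion of their union. Then $Z:\cH\to\cH$ is a polynomial map, and
\begin{equation}\label{eq:Z}
Z(x)\perp\cH_0,\qquad\ip{Z(x)}{Z(y)}=\xi'(\ip xy),\qquad DZ(x)^*Z(y)=\xi''(\ip xy)\,y .
\end{equation}
The limit of $H/N$ will be
\[
h(x)=\ip x{Z(x)},\qquad\text{with}\qquad\nabla h(x)=Z(x)+DZ(x)^*x .
\]

Let $D_k$ be the orthogonal projection on $\cH_k$, with $D_{-1}=0$. For $J\subset\R_+$, let $\Pi_J$ project on the smallest closed subspace that contains $L^2(J)$ and is stable under $Z$. Write $\Pi_s=\Pi_{[0,s]}$. Testing against the spanning vectors and using \eqref{eq:Z}, we get
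\begin{equation}\label{eq:proj}
D_{k+1}Z(x)=Z(D_kx),\qquad\Pi_JZ(x)=Z(\Pi_Jx),\qquad\Pi_JDZ(x)=DZ(\Pi_Jx)\Pi_J .
\end{equation}
In particular, $\nabla h$ preserves the range of $\Pi_J$. Induction on $k$ shows that $\Pi_J\Pi_{J'}=\Pi_{J\cap J'}$, and that $s\mapsto\Pi_sx$ moves continuously from $0$ to $x$ as $s$ goes from $0$ to $\infty$.

A \emph{program} is a finite list of vectors in $\R^N$, produced by instructions that do not depend on $N$. Each vector is one of the following: an integral $\int f\,\de\bB$ with $f\in\cH_0$, a linear combination of earlier vectors, or $\nabla H$ at an earlier vector. Executing the same instructions in $\cH$, with $f$ and $\nabla h$, gives the \emph{profile} of each vector.

\begin{lemma}\label{lem:se}
If $\bx,\by$ are vectors of a program with profiles $x,y$, then $\plim\ip\bx\by_N=\ip xy$.
\end{lemma}

More generally, write $\bx\rightsquigarrow x$ if for each $\eps>0$ there is a program vector $\by$, with profile $y$, such that $\|x-y\|\le\eps$ and $\mathbb P(\|\bx-\by\|_N>\eps)\to0$. Lemma \ref{lem:se} extends to such vectors. By \eqref{eq:smooth}, the relation is preserved by taking gradients, and by linear combinations whose coefficients converge in probability to constants. Also $H(\bx)/N=\int_0^1\ip\bx{\nabla H(s\bx)}_N\de s\to h(x)$.

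We say that $\bx\rightsquigarrow x$ is \emph{available at time $t_0$} if it is a function of $H$ and $(\bB_s)_{s\le t_0}$, and $\Pi_{t_0}x=x$. A \emph{state} is such a vector with values in a sphere $\Sph(r)$. For instance, $\sqrt r\,\bB_1/\|\bB_1\|_N$ is a uniformly distributed state. For a state we set
\[
e(\bx)=h(x),\qquad I(\bx;\beta)=\liminf_NI_N(\bx;\beta),\qquad\overline\Phi(\bx;\beta)=\limsup_N\Phi_N(\bx;\beta).
\]

\begin{lemma}\label{lem:flow}
Start \eqref{eq:sde} at time $t_0$ from a state available at $t_0$, with $U_t(\bx)=\beta_tH(\bx)+\bw_t\cdot\bx$. Here $\bw_t\rightsquigarrow w_t$ is a combination, with Lipschitz deterministic coefficients, of finitely many vectors available at $t_0$. Then $\bx_t$ is a state available at $t$. Its profile is the unique solution of
\begin{equation}\label{eq:flow}
x_t=x_{t_0}+\int_{t_0}^t(g_u-\mu_ux_u)\,\de u+\sqrt2\,\one_{[t_0,t]},\qquad
g_u=\beta_u\nabla h(x_u)+w_u,\quad\mu_u=\frac{1+\ip{x_u}{g_u}}r .
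\end{equation}
If $\bw=0$, then also $\E[\bx_t\mid H,\bx_{t_0}]\rightsquigarrow\Pi_{t_0}x_t$.
\end{lemma}

From now on we restart the clock at the beginning of each run. Consider a run at constant $\beta$ with $\bw=0$, and let $\Pi$ be the projection associated with its starting time. Define the \emph{center} and the two overlaps by
\[
m_t=\Pi x_t,\qquad C(t,u)=\ip{x_t}{x_u},\qquad Q(t,u)=\ip{m_t}{m_u}.
\]
Define the response function, for $t\ge u\ge0$, by $R(u,u)=1$ and
\begin{equation}\label{eq:R}
\partial_tR(t,u)=-\mu_tR(t,u)+\beta^2\int_u^t\xi''(C(t,s))R(t,s)R(s,u)\,\de s .
\end{equation}

\begin{lemma}\label{lem:response}
For such a run,
\begin{align}
x_t&=m_t+\beta\int_0^tR(t,u)\big[Z(x_u)-Z(m_u)\big]\de u+\sqrt2\,R(t,\cdot)\one_{[0,t]},\label{eq:rep}\\
\dot m_t&=\beta\nabla h(m_t)-\mu_tm_t+\beta^2\int_0^tR(t,u)\big[\xi''(C(t,u))-\xi''(Q(t,u))\big]m_u\,\de u,\label{eq:center}\\
h(x_t)&=h(m_t)+\beta\int_0^tR(t,u)\big[\xi'(C(t,u))-\xi'(Q(t,u))\big]\de u .\label{eq:energy}
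\end{align}
\end{lemma}

Lemmas \ref{lem:se}--\ref{lem:response} are proved in Appendices \ref{app:se}--\ref{app:response}. The next lemma limits the energy and the stability of the points that a first order method can reach.

\begin{lemma}\label{lem:geom}
Suppose $\xi''(0)>0$, and let $m\in\cH$ have $\|m\|^2=q$.
\begin{itemize}
\item[(a)] $h(m)\le A(q)$.
\item[(b)] If $\|\nabla h(m)-\lambda m\|\le\eta$ and $0<d<q$, then
\[
\lambda\le\sqrt{\xi''(q)}+\sqrt{\xi''(q)+d\,\xi'''(q)}+\eta/\sqrt d .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $q_k=\|D_km\|^2$. By \eqref{eq:proj}, $\|(D_{k+1}-D_k)Z(m)\|^2=\xi'(q_k)-\xi'(q_{k-1})$. Therefore
\[
h(m)\le\frac12\sum_{k\ge0}\Big\{\sqrt{\xi''(q_k)}\,(q_{k+1}-q_k)+\frac{\xi'(q_k)-\xi'(q_{k-1})}{\sqrt{\xi''(q_k)}}\Big\}.
\]
Each of the two sums is at most $A(q)$, because $\xi''$ is nondecreasing.

(b) Choose $s$ so that $z=m-\Pi_sm$ has $\|z\|^2=d$. By \eqref{eq:proj}, $\Pi_sDZ(m)z=0$. Hence
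\[
\lambda d-\eta\sqrt d\le\ip{\nabla h(m)}z=\ip{Z(m)-Z(\Pi_sm)}z+\ip z{DZ(m)z}.
\]
Now apply Cauchy--Schwarz, using $\|Z(m)-Z(\Pi_sm)\|^2=\xi'(q)-\xi'(q-d)\le\xi''(q)d$ and $\|DZ(m)z\|^2=\xi''(q)d+\xi'''(q)d^2$.
\end{proof}

\subsection{Part II: Nearly stationary states}

Small Fisher information implies approximate stationarity, reversibility and fluctuation-dissipation. The following lemma is proved in Appendix \ref{app:rev}.

\begin{lemma}\label{lem:rev}
Run the dynamics at constant $\beta\le\bar\beta$ from a state $\bx$ on $\Sph(r)$. For $0\le u\le t\le T$, each of
\begin{gather*}
\mu_t-\mu_0,\qquad h(x_t)-h(x_0),\qquad C(t,u)-C(t-u,0),\\
Q(t,u)-C(t+u,0),\qquad r-C(t,u)-\int_u^tR(t,s)\,\de s
\end{gather*}
is at most $C_T\sqrt{I(\bx;\beta)}$ in absolute value. The constant depends only on $T,\xi,r,\bar\beta$.
\end{lemma}

\begin{proposition}\label{prop:local}
Let $(\xi,r)$ be admissible, $\beta_n\to\beta$, and $q=q_\beta$. Let $\bx^n$ be states on $\Sph(r)$ with $I(\bx^n;\beta_n)\to0$. Run the dynamics from $\bx^n$ at constant $\beta_n$, and omit $n$ from the notation. Along a subsequence, there is a nonincreasing $C^1$ function $c$, with $c(0)=r$ and $c(\infty)=q$, such that locally uniformly in $t\ge u\ge0$,
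\begin{gather}
C(t,u)\to c(t-u),\qquad Q(t,u)\to c(t+u),\qquad R(t,u)\to-c'(t-u),\notag\\
h(x_t)-h(x_0)\to0,\qquad\mu_t\to\mu:=\frac1{r-q}+\beta^2\big(\xi'(r)-\xi'(q)\big).\label{eq:mu}
\end{gather}
Moreover, as $n\to\infty$ and then $t\to\infty$,
\begin{equation}\label{eq:tap}
h(x_t)-h(m_t)\to\beta\,\xi_q(r-q),\qquad\big\|\nabla h(m_t)-2\sqrt{\xi''(q)}\,m_t\big\|\to0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:flow}, the paths $x_t$ are equicontinuous. By Lemma \ref{lem:rev}, along a subsequence $\mu_t$ tends to a constant $\mu$, and $C,Q$ converge as stated for some continuous $c$. We have $c\ge0$, since $c(2t)=\lim\|m_t\|^2$. By the stability of \eqref{eq:R} (Appendix \ref{app:response}), $R(t,u)\to\varrho(t-u)$, where
\begin{equation}\label{eq:rho}
\varrho'=-\mu\varrho+\beta^2\big(\xi''(c)\varrho\big)*\varrho,\qquad\varrho(0)=1 .
\end{equation}
The solution is positive, and Lemma \ref{lem:rev} gives $\varrho=-c'$. For now let $q$ denote $c(\infty)\in[0,r)$. Then $\int\varrho=r-q$ and $\int\xi''(c)\varrho=\xi'(r)-\xi'(q)$. Both $\varrho$ and $\varrho'$ are integrable, so $\varrho(\infty)=0$. Integrating \eqref{eq:rho} over $\R_+$ gives the formula for $\mu$ in \eqref{eq:mu}.

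Dominated convergence in \eqref{eq:energy} gives the first limit in \eqref{eq:tap}. Next,
\[
\|m_t-m_u\|^2\to c(2t)+c(2u)-2c(t+u),
\]
and the right side vanishes as $t,u\to\infty$. Integrate \eqref{eq:center} over $[t,t+1]$ and use dominated convergence again. As $n\to\infty$ and then $t\to\infty$, we obtain
\begin{equation}\label{eq:crit}
\|\beta\nabla h(m_t)-\kappa m_t\|\to0,\qquad\kappa=\frac1{r-q}+\beta^2\xi''(q)(r-q).
\end{equation}

Suppose $q>0$. Then $\beta>0$ by \eqref{eq:crit}. Lemma \ref{lem:geom}(b), with $d\to0$ taken last, gives $\kappa\le2\beta\sqrt{\xi''(q)}$. The arithmetic-geometric mean inequality gives the reverse bound, with equality only under \eqref{eq:marg}. Thus $q=q_\beta$, and the second limit in \eqref{eq:tap} follows.

Suppose $q=0$. The second limit in \eqref{eq:tap} is then trivial, and we must show $\beta\le\beta_c$. For $s>0$ let $y=\int e^{-st}\varrho(t)\,\de t<r$. The Laplace transform of \eqref{eq:rho} and the formula for $\mu$ give
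\[
\frac1y-\frac1r=s+\beta^2\int_0^\infty(1-e^{-st})\,\xi''(c(t))\varrho(t)\,\de t\ge\beta^2\xi''(0)(r-y).
\]
Dividing by $r-y$ and letting $s\to0$ gives $\beta^2\xi''(0)r^2\le1$.
\end{proof}

Combine \eqref{eq:tap} with Lemma \ref{lem:geom}(a), and argue by contradiction along sequences. For each $\bar\beta$ we get a bounded nondecreasing function $\omega$, with $\omega(0+)=0$, such that every state satisfies
\begin{align}
e(\bx)&\le e_*(\beta)+\omega\big(I(\bx;\beta)\big)&&\text{for }\beta\le\bar\beta,\label{eq:eup}\\
|e(\bx)-\beta\xi(r)|&\le\omega\big(I(\bx;\beta)\big)&&\text{for }\beta\le\beta_c .\label{eq:ehigh}
\end{align}

\subsection{Part III: An upper bound on the free energy}

\begin{proposition}\label{prop:upper}
If $(\xi,r)$ is admissible, then $\overline\Phi(\bx;\beta)\le\Phi_*(\beta;r)$ for every state $\bx$ on $\Sph(r)$ and every $\beta\ge0$.
\end{proposition}

\begin{proof}
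We may assume that $\overline\Phi(\bx;\beta)$ is finite, and restrict to a subsequence of $N$ that attains it. Run the dynamics from $\bx$ with $\beta_t=\beta-vt$ until time $\beta/v$. The final free energy is at most $\frac12\log r$. By \eqref{eq:balance} and Fatou's lemma,
\[
\overline\Phi(\bx;\beta)+\int_0^{\beta/v}I(\bx_t;\beta_t)\,\de t\le\frac12\log r+v\int_0^{\beta/v}e(\bx_t)\,\de t .
\]
The right side is bounded uniformly in $v$. Hence $v\int I\,\de t\to0$ as $v\to0$, and so $v\int\omega(I)\,\de t\to0$. By \eqref{eq:eup}, the right side is at most $\frac12\log r+\int_0^\beta e_*+o(1)=\Phi_*(\beta;r)+o(1)$.
\end{proof}

\subsection{Part IV: The deficit inequality}

Admissibility is an open condition in $r$. Under Assumption \ref{ass}, fix $r_+>1$ such that $(\xi,r_+)$ is admissible. Unless stated otherwise, $\beta_c,q_\beta,e_*,\Phi_*$ now refer to $r=1$.

\begin{proposition}\label{prop:deficit}
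Let $C_0=r_+/(\beta_c(r_+-1))$. For all $\bar\beta,\eps>0$ there is $\eta>0$ such that every state $\bx$ on $\Sph(1)$ with $I(\bx;\beta)\le\eta$ and $\beta\le\bar\beta$ satisfies
\[
|e_*(\beta)-e(\bx)|\le C_0\big(\Phi_*(\beta)-\overline\Phi(\bx;\beta)\big)+\eps .
\]
\end{proposition}

The proof rests on two lemmas. The first builds a hotter state around a given center, from which the center can be recovered. For $q\in(0,1)$ put
\[
b=r_+-q,\qquad\beta_+=\frac1{b\sqrt{\xi''(q)}},\qquad\lambda=2\sqrt{\xi''(q)} .
\]

\begin{lemma}\label{lem:channel}
For every $q\in(0,1)$ and $\eps>0$ there is $\eta>0$ with the following property. Let $\bmm\rightsquigarrow m$ be available at time $t_1$, with
\[
\|\bmm\|_N\le2,\qquad\|m\|^2=q,\qquad\|\nabla h(m)-\lambda m\|\le\eta .
\]
Then there is a vector $\hat\bmm$, determined by $H$, $\bmm$ and the increments of $\bB$ after $t_1$, such that $\mathbb P(\|\hat\bmm-\bmm\|_N>\eps)\to0$ and
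\[
\limsup_N\frac1N\MI(\bmm;\hat\bmm\mid H)\le\beta_+\big(A(q)-h(m)\big)+\eps .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the model around $m$.} The pair $(\xi_q,b)$ is admissible, and its critical inverse temperature is $\beta_+$. Let $\widetilde\cH,\widetilde Z,\tilde h$ be the objects of Part I for the mixture $\xi_q$. Define $\iota:\widetilde\cH\to\ker\Pi_{t_1}$ recursively by
\[
\iota f=f(\cdot-t_1)\one_{[t_1,\infty)}\quad(f\in\widetilde\cH_0),\qquad\iota\widetilde Z(z)=Z(m+\iota z)-Z(m).
\]
Since $\xi_q'(u)=\xi'(q+u)-\xi'(q)$, induction with \eqref{eq:Z} and \eqref{eq:proj} shows that $\iota$ is a well-defined linear isometry. For $z=f+\sum_j\alpha_j\widetilde Z(y_j)$, the same identities give
\begin{equation}\label{eq:embed}
h(m+\iota z)=h(m)+\tilde h(z),\qquad\nabla h(m+\iota z)=\nabla h(m)+\iota\nabla\tilde h(z)+\theta(z)m,
\end{equation}
where
\begin{equation}\label{eq:theta}
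\theta(z)=\frac1q\ip{\iota z}{DZ(m+\iota z)m}=\sum_j\alpha_j\big[\xi''(q+\ip z{y_j})-\xi''(q)\big].
\end{equation}
The first expression shows that $\theta$ is continuous, so \eqref{eq:embed} holds for all $z$. The second shows that $\theta$ does not depend on $m$ or $t_1$.

\emph{Step 2: a schedule for that model.} Anneal the model $(\xi_q,b)$ from the uniform state with $\beta_t=vt$, up to $\beta_+$. By \eqref{eq:balance}, $\int I\,\de t\le C$. So we can stop at some $\beta^v\in[\beta_+-\sqrt v,\beta_+]$ where $I\le C\sqrt v$. From then on keep $\beta_t=\beta^v$. Let $z_t$ be the profile and $\mu_t$ the multiplier in \eqref{eq:flow}. By \eqref{eq:ehigh},
\begin{equation}\label{eq:work}
\int\tilde h(z_t)\,\dot\beta_t\,\de t\to\frac{\beta_+^2}2\xi_q(b)\qquad\text{as }v\to0 .
\end{equation}

Set $\nu_t=\mu_t-\beta_t\theta(z_t)$. Along a sequence $v\to0$, apply Proposition \ref{prop:local} at the stopping time, and temporarily count time from there. We have $c(\infty)=0$. Inserting \eqref{eq:rep} in the first expression of \eqref{eq:theta} gives
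\[
\theta(z_t)=O\big(\sqrt{Q(t,t)}\big)+\beta^v\int_0^tR(t,u)\big[\xi''(q+C(t,u))-\xi''(q+Q(t,u))\big]\de u .
\]
As $v\to0$ and then $t\to\infty$, this tends to $\beta_+[\xi_q'(b)-b\,\xi''(q)]$. By \eqref{eq:mu}, $\mu_t\to1/b+\beta_+^2\xi_q'(b)$. Therefore
\[
\nu_t\to\frac1b+\beta_+^2b\,\xi''(q)=\beta_+\lambda,
\]
uniformly on time windows of fixed length.

Choose $L$ with $L^{-2}\int_0^L\!\int_0^Lc(|t-u|)\,\de t\,\de u<\eps^2/9$. Let $\eta>0$, to be fixed below in terms of $L$. Taking a long waiting time and then a small $v$, we obtain a schedule and a time $T$ after the stop with the following properties. The two sides of \eqref{eq:work} differ by at most $\eta$, and
\begin{equation}\label{eq:protocol}
|\beta_T-\beta_+|\le\eta,\qquad\sup_{T\le t\le T+L}|\nu_t-\beta_T\lambda|\le\eta,\qquad\Big\|\frac1L\int_T^{T+L}z_t\,\de t\Big\|\le\frac\eps3 .
\end{equation}
None of these choices depends on $\bmm$.

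\emph{Step 3: the hotter state.} Return to the original $H$. Let $\by_0$ be the radial projection on $\Sph(r_+)$ of $\bmm+\sqrt b\,(\bB_{t_1+1}-\bB_{t_1})$. Run \eqref{eq:sde} on $\Sph(r_+)$ from $\by_0$, with the schedule of Step 2 and the potential
\[
U_t(\by)=\beta_tH(\by)+\bw_t\cdot\by,\qquad\bw_t=\nu_t\bmm-\beta_t\nabla H(\bmm).
\]
Put $y_t=m+\iota z_t$. The function $\nu_t$ is Lipschitz. Indeed, $\mu_t$ and $\theta(z_t)$ are polynomials in $z_t$ and $y_t$ respectively, with gradients orthogonal to future noise increments. The noise in \eqref{eq:flow} thus contributes only at second order.

By \eqref{eq:embed},
\[
\beta_t\nabla h(y_t)+w_t=\beta_t\,\iota\nabla\tilde h(z_t)+\mu_tm .
\]
The multiplier associated with this force is $(\mu_tb+\mu_tq)/r_+=\mu_t$. Hence $y_t$ solves \eqref{eq:flow}, and $\by_t\rightsquigarrow y_t$ by Lemma \ref{lem:flow}.

Radial projection sends $\mathcal N(0,r_+\bm I)$ to $\sigma_{r_+}$. Data processing, applied to the pair $\mathcal N(\bmm,b\bm I)$ and $\mathcal N(0,r_+\bm I)$, gives $\liminf_NS_N(\by_0\mid\bmm)\ge\frac12\log b$. Now integrate \eqref{eq:balance}, conditioning on $\bmm$. The terms with $\bw_t$ cancel in the limit, because $\ip{w_t}{y_t}=\ip{w_t}m$ and $\ip{\dot w_t}{y_t}=\ip{\dot w_t}m$. Using \eqref{eq:embed} and \eqref{eq:work}, we get
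\begin{align*}
\beta_Th(y_T)+\liminf_NS_N(\by_T\mid\bmm)
&\ge\frac12\log b+\beta_+h(m)+\frac{\beta_+^2}2\xi_q(b)-C\eta\\
&=\Phi_*(\beta_+;r_+)-\beta_+\big(A(q)-h(m)\big)-C\eta .
\end{align*}
The equality holds because $q$ solves \eqref{eq:marg} for $(\beta_+,r_+)$. On the other hand $\by_T$ is a state, so Proposition \ref{prop:upper} gives
\[
\beta_Th(y_T)+\limsup_NS_N(\by_T)\le\Phi_*(\beta_+;r_+)+C\eta .
\]
Subtracting the two bounds,
\begin{equation}\label{eq:mi}
\limsup_N\frac1N\MI(\bmm;\by_T\mid H)\le\beta_+\big(A(q)-h(m)\big)+C\eta .
\end{equation}

\emph{Step 4: recovering the center.} Starting from $\by_T$, run the dynamics at inverse temperature $\beta_T$ \emph{without} the field $\bw$, for time $L$. Let $\hat\bmm$ be the time average of this run. It depends on $\bmm$ only through $(H,\by_T)$, so \eqref{eq:mi} also bounds $\MI(\bmm;\hat\bmm\mid H)$.

By \eqref{eq:protocol} and the hypothesis on $m$, we have $\|w_t\|\le C\eta$ on $[T,T+L]$. By Gronwall's inequality in \eqref{eq:flow}, the profile of the new run stays within $Ce^{CL}\eta$ of $y_t$. Here $C$ depends only on $\xi,r_+,q$. So the profile of $\hat\bmm$ is within $\eps/3+Ce^{CL}\eta$ of $m$. Choosing $\eta$ small completes the proof.
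\end{proof}

The second lemma is a TAP upper bound on the entropy that remains once the center is known approximately. It is proved in Appendix \ref{app:band}.

\begin{lemma}\label{lem:band}
Fix $q\in(0,1)$ and $\bar\beta$. There is $C$ such that the following holds for small $\eps>0$. Run the dynamics at constant $\beta\le\bar\beta$ from a state $\bx_0$ on $\Sph(1)$, up to a time $\tau$ with $|\|m_\tau\|^2-q|\le\eps$. Let $\hat\bmm$ be conditionally independent of $\bx_\tau$ given $(H,\bx_0)$, with $\mathbb P(\|\hat\bmm-\E[\bx_\tau\mid H,\bx_0]\|_N>\eps)\to0$. Then
\[
\beta h(x_\tau)+\limsup_NS_N(\bx_\tau\mid\hat\bmm)\le\beta h(m_\tau)+\frac{\beta^2}2\xi_q(1-q)+\frac12\log(1-q)+C\eps^{1/3}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:deficit}]
If the claim fails, there are counterexamples $(\bx^n,\beta_n)$ with $I(\bx^n;\beta_n)\to0$. We may assume that $\beta_n\to\beta$, that $e_*(\beta_n)-e(\bx^n)\to\Delta$, and that the conclusions of Proposition \ref{prop:local} hold. By Proposition \ref{prop:upper}, $\Delta\neq0$. Then \eqref{eq:eup} gives $\Delta>0$. If $\beta\le\beta_c$, then $\|m_t\|\to0$ and \eqref{eq:tap} gives $\Delta=0$. So $\beta>\beta_c$ and $q=q_\beta\in(0,1)$.

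Fix $\delta>0$, and take $\eta$ from Lemma \ref{lem:channel} with accuracy $\delta$. Run the dynamics from $\bx_0=\bx^n$ at constant $\beta_n$, and set
\[
\bmm=\frac{\sqrt q}{\|m_\tau\|}\,\E[\bx_\tau\mid H,\bx_0].
\]
Choose $\tau$ large and then $n$ large. By Lemma \ref{lem:flow} and Proposition \ref{prop:local}, $\bmm$ satisfies the hypotheses of Lemma \ref{lem:channel}. In addition, $\|m-m_\tau\|\le\delta$ and $|A(q)-h(m)-\Delta|\le\delta$.

Construct $\hat\bmm$ using only Brownian increments after time $\tau$. Given $H$, the variables $\bx_\tau,\bx_0,\bmm,\hat\bmm$ form a Markov chain in this order. By \eqref{eq:balance} and data processing,
\[
\Phi_N(\bx^n;\beta_n)\le\Phi_N(\bx_\tau;\beta_n)\le\frac{\beta_n}N\E H(\bx_\tau)+S_N(\bx_\tau\mid\hat\bmm)+\frac1N\MI(\bmm;\hat\bmm\mid H).
\]
Let $N\to\infty$ and then $n\to\infty$. By Lemma \ref{lem:band}, the first two terms contribute at most $\Phi_*(\beta)-\beta\Delta+C\delta^{1/3}$. By Lemma \ref{lem:channel}, the last contributes at most $\beta_+\Delta+C\delta$. Letting $\delta\to0$,
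\[
\liminf_n\big\{\Phi_*(\beta_n)-\overline\Phi(\bx^n;\beta_n)\big\}\ge(\beta-\beta_+)\Delta .
\]
By \eqref{eq:marg}, $\beta-\beta_+=\beta(r_+-1)/(r_+-q)\ge1/C_0$. This contradicts the choice of $(\bx^n,\beta_n)$.
\end{proof}

\subsection{Part V: Conclusion}

The limit $e(t)=h(x_t)$ exists by Lemma \ref{lem:flow}. Note that $\beta_t\le V$. Put
\[
\Delta(t)=e_*(\beta_t)-e(t),\qquad I(t)=I(\bx_t;\beta_t),\qquad Y(t)=\int_0^t|\Delta(u)|\,|\dot\beta_u|\,\de u .
\]
Initially $\Phi_N=\Phi_*=0$. By \eqref{eq:balance}, Fatou's lemma and $\Phi_*'=e_*$,
\begin{equation}\label{eq:second}
\Big\{\Phi_*(\beta_t)-\liminf_N\Phi_N(\bx_t;\beta_t)\Big\}+\int_0^tI(u)\,\de u\le Y(t).
\end{equation}
The term in braces is nonnegative by Proposition \ref{prop:upper}. Since $|\Delta|\le C$, we get $\int_0^\infty I\le CV$.

Fix $\delta>0$, and take $\eta$ from Proposition \ref{prop:deficit} with accuracy $\delta$. Together with \eqref{eq:second}, that proposition gives
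\begin{equation}\label{eq:final}
|\Delta(t)|\le C_0Y(t)+\delta+C\one\{I(t)>\eta\}.
\end{equation}
The set $\{I>\eta\}$ has measure at most $CV/\eta$. Multiply by $|\dot\beta_t|\le v_0$ and apply Gronwall's inequality:
\[
Y(\infty)\le e^{C_0V}\big(\delta V+CVv_0/\eta\big).
\]
Since $\delta$ is arbitrary, $Y(\infty)\to0$ as $v_0\to0$, uniformly over the allowed schedules. The claim on the free energy follows from \eqref{eq:second} and Proposition \ref{prop:upper}.

Finally, \eqref{eq:second} gives $\int_0^\infty I\to0$. So for small $v_0$, every interval $[t,t+\delta]$ contains a time with $I\le\eta$. At that time $|\Delta|\le2\delta$ by \eqref{eq:final}. By \eqref{eq:flow}, $\Delta$ has a modulus of continuity that is uniform over these schedules. This proves the claim on the energy for every $t$. Equation \eqref{eq:alg} follows by taking $\beta_t=\min(vt,\beta)$. \qed

\appendix
\section{Auxiliary lemmas for the proof of Theorem \ref{thm:main}}

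\subsection{Proof of Lemma \ref{lem:se}}\label{app:se}

Let $\bx^0,\bx^1,\dots$ be the points at which the program evaluates $\nabla H$, in order. By induction and \eqref{eq:Z}, their profiles satisfy
\[
x^k=f_k+\sum_{j<k}\alpha_{kj}Z(x^j),\qquad\nabla h(x^k)=Z(x^k)+\sum_{j<k}\alpha_{kj}\xi''(\ip{x^k}{x^j})\,x^j
\]
for some $f_k\in\cH_0$ and scalars $\alpha_{kj}$. Define
\begin{equation}\label{eq:amp}
\bz^k=\nabla H(\bx^k)-\sum_{j<k}\alpha_{kj}\xi''(\ip{x^k}{x^j})\,\bx^j .
\end{equation}
Every vector of the program is obtained from the expansion of its profile by replacing $f$ with $\int f\,\de\bB$ and $Z(x^j)$ with $\bz^j$. Thus \eqref{eq:amp} is an AMP iteration with linear update functions.

We use the following case of \cite[Proposition 3.1]{AMS21}. Let $\bm g$ be a standard Gaussian vector independent of $H$. Suppose that $\bx^k=\varphi_k(\bm g)+\sum_{j<k}\alpha_{kj}\bz^j$ in \eqref{eq:amp}, where the $\varphi_k$ are Lipschitz, act entrywise, and have Gaussian inner products $\ip{f_j}{f_k}$. Then the empirical law of the coordinates of $(\bm g,\bz^0,\dots,\bz^k)$ converges in probability, with second moments. In the limit, the $z^j$ are centered Gaussian, independent of $g$, with covariances $\xi'(\ip{x^j}{x^l})$.

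The program uses finitely many $f\in\cH_0$. Represent an orthonormal basis of their span by Lipschitz functions that are orthonormal for the Gaussian measure. The two families of initial vectors have the same limiting Gram matrix. So a rotation independent of $H$ maps one to the other, up to $o(1)$ in $\|\cdot\|_N$. The law of $H$ is rotation invariant, and programs are stable by \eqref{eq:smooth}. Hence the limiting inner products are those in \eqref{eq:Z}. \qed

\subsection{Proof of Lemma \ref{lem:flow}}\label{app:flow}

Multiply the drift $g-\mu x$ in \eqref{eq:flow} by a Lipschitz cutoff in $\|x\|^2$, equal to one on $[0,r]$ and zero beyond $r+1$. The resulting drift $\Psi_t$ is bounded and Lipschitz. So the modified equation has a unique solution by contraction, and $\Pi_tx_t=x_t$. With probability tending to one, the analogous drift $\bm\Psi_t$ on $\R^N$ is bounded and Lipschitz uniformly in $N$, by \eqref{eq:smooth}. Equation \eqref{eq:sde} reads
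\[
\bx_t=\bx_{t_0}+\int_{t_0}^t\bm\Psi_u(\bx_u)\,\de u+\sqrt2(\bB_t-\bB_{t_0})+\int_{t_0}^t\frac{\bx_u}{rN}\big(\de u-\sqrt2\,\bx_u\cdot\de\bB_u\big).
\]
By Doob's inequality, the last term is $o(1)$ in $\|\cdot\|_N$, uniformly on bounded intervals.

Discretize both equations by the Euler scheme with step $\delta$, dropping that term. With probability tending to one, all Brownian increments within a step have $\|\cdot\|_N$-norm at most $2\sqrt\delta$. By Gronwall's inequality, both discretization errors are at most $C\sqrt\delta+o(1)$. The Euler iterates in $\R^N$ have the Euler iterates in $\cH$ as profiles. Letting $\delta\to0$ gives $\bx_t\rightsquigarrow x_t$, and the same holds for time averages. In particular $\|x_t\|^2=r$, so the cutoff is inactive.

For the last claim, perform $k$ runs from $\bx_{t_0}$, driven by increments of $\bB$ on disjoint intervals $J_1,\dots,J_k$ after $t_0$. Their average differs from $\E[\bx_t\mid H,\bx_{t_0}]$ by at most $r/k$ in mean square. The $j$th profile lies in the range of $\Pi_{[0,t_0]\cup J_j}$. Exchanging two of the intervals induces an isometry of $\cH$ that commutes with $Z$ and fixes the range of $\Pi_{t_0}$. So all $k$ profiles have the same projection $\Pi_{t_0}x_t$. Their remaining parts are orthogonal, since $\Pi_J\Pi_{J'}=\Pi_{J\cap J'}$. Their average is therefore within $\sqrt{r/k}$ of $\Pi_{t_0}x_t$. Let $k\to\infty$. \qed

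\subsection{Proof of Lemma \ref{lem:response}}\label{app:response}

The coefficients of \eqref{eq:R} are bounded. Its Picard iterates are dominated by the solution of $\varrho'=C\varrho+C\varrho*\varrho$ with $\varrho(0)=1$, namely $e^{Ct}\sum_kC^kt^{2k}/(k!(k+1)!)$. Hence $R$ exists globally. By Gronwall's inequality in $t-u$, it is unique and depends continuously on the coefficients.

Let $z_t=x_t-m_t$. By \eqref{eq:proj}, $DZ(x_t)^*m_t=DZ(m_t)^*m_t$, and this vector lies in the range of $\Pi$. So \eqref{eq:flow} splits into
\begin{align}
\dot m_t&=\beta\nabla h(m_t)-\mu_tm_t+\beta\,\Pi DZ(x_t)^*z_t,\label{eq:split}\\
\de z_t&=\big[-\mu_tz_t+\beta(1-\Pi)DZ(x_t)^*z_t\big]\de t+\de W_t,\notag
\end{align}
where $W_t=\beta\int_0^t[Z(x_u)-Z(m_u)]\de u+\sqrt2\,\one_{[0,t]}$. Let $\tilde z_t=\int_0^tR(t,u)\,\de W_u$, so that \eqref{eq:rep} asserts $z=\tilde z$. By \eqref{eq:R} and \eqref{eq:Z} respectively,
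\begin{align}
\de\tilde z_t&=\Big[-\mu_t\tilde z_t+\beta^2\int_0^t\xi''(C(t,u))R(t,u)\tilde z_u\,\de u\Big]\de t+\de W_t,\notag\\
DZ(x_t)^*\tilde z_t&=\beta\int_0^tR(t,u)\big[\xi''(C(t,u))x_u-\xi''(Q(t,u))m_u\big]\de u .\label{eq:ons}
\end{align}
Therefore $d_t=z_t-\tilde z_t$ satisfies $d_0=0$ and
\[
\dot d_t=-\mu_td_t+\beta(1-\Pi)DZ(x_t)^*d_t+\beta^2\int_0^t\xi''(C(t,u))R(t,u)d_u\,\de u .
\]
Thus $d=0$, which proves \eqref{eq:rep}. Substituting \eqref{eq:ons} in \eqref{eq:split} gives \eqref{eq:center}. Pairing \eqref{eq:rep} with $Z(x_t)$ gives \eqref{eq:energy}. \qed

\subsection{Proof of Lemma \ref{lem:rev}}\label{app:rev}

Given $H$, let $P_t$ be the semigroup and $\mathcal L$ its generator. The sphere has nonnegative Ricci curvature, and the spherical Hessian of $\beta H$ is bounded by $CM_N$. The Bakry--\'Emery estimate \cite{BGL14} gives
\[
|\nabla_{\rm sp}P_tf|\le e^{CM_Nt}P_t|\nabla_{\rm sp}f| .
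\]
Let $F_t(\by)=\E[\bx_t\mid H,\bx_0=\by]$, and let $\nabla F_t$ be the matrix whose rows are the spherical gradients of its coordinates. The estimate gives $\|\nabla F_t\|_{\rm op}\le e^{CM_Nt}$. Now apply it to the density $f_u=P_uf_0$ of $\Law(\bx_u\mid H)$ with respect to $\pi_\beta$. With Cauchy--Schwarz, it shows that the Fisher information given $H$ grows by at most a factor $e^{2CM_Nu}$.

For smooth $\varphi,\psi$, integration by parts gives
\begin{equation}\label{eq:ibp}
\int\psi\,\mathcal L\varphi\,f_u\,\de\pi_\beta=-\int\big(\nabla_{\rm sp}\varphi\cdot\nabla_{\rm sp}\psi+\psi\,\nabla_{\rm sp}\varphi\cdot\nabla_{\rm sp}\log f_u\big)f_u\,\de\pi_\beta .
\end{equation}
Write $\approx$ for equality up to $C_T\sqrt{I_N(\bx;\beta)}$. Factors $e^{CM_NT}$ are absorbed by Cauchy--Schwarz in the expectation over $H$. Define
\[
G_u(s,t)=\E\ip{F_s(\bx_u)}{F_t(\bx_u)}_N .
\]

First take $\psi=1$ in \eqref{eq:ibp}. Let $\varphi(\by)$ be $H(\by)/N$, $\ip\by{\nabla H(\by)}_N$ or $\ip{F_s(\by)}\by_N$. In each case $|\nabla_{\rm sp}\varphi|\le e^{C_TM_N}/\sqrt N$. Hence $\partial_u\E\varphi(\bx_u)\approx0$, and in particular $\partial_uG_u(s,0)\approx0$.

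Next apply \eqref{eq:ibp} to the coordinates of $F_s$ and $F_t$, and sum:
\[
\partial_sG_u(s,t)\approx-\frac1N\E\,\Tr\big(\nabla F_s\nabla F_t^{\sf T}\big)(\bx_u).
\]
The right side is symmetric in $s,t$, so $G_0(s,t)\approx G_0(s+t,0)$. Since $\nabla F_0$ is the tangent projection, we also get
\[
\partial_u\E\ip{\bx_t}{\bx_u}_N=\frac{\de}{\de u}G_u(t-u,0)\approx\frac1N\E\,\Tr\nabla F_{t-u}(\bx_u).
\]
It\^o's formula gives
\begin{equation}\label{eq:mart}
\bx_t=F_t(\bx_0)+\sqrt2\int_0^t\nabla F_{t-s}(\bx_s)\,\de\bB_s .
\end{equation}
Therefore $r-\E\ip{\bx_t}{\bx_u}_N\approx2^{-1/2}\,\E\ip{\bx_t}{\bB_t-\bB_u}_N$.

Let $N\to\infty$ along a subsequence that attains $I(\bx;\beta)$. By Lemma \ref{lem:flow} and uniform integrability, $G_u(s,0)\to C(u+s,u)$ and $G_0(s,t)\to Q(s,t)$. By \eqref{eq:rep}, $\E\ip{\bx_t}{\bB_t-\bB_u}_N\to\sqrt2\int_u^tR(t,s)\,\de s$. All five estimates follow. \qed

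\subsection{Proof of Lemma \ref{lem:band}}\label{app:band}

Write $\bar\bmm=\E[\bx_\tau\mid H,\bx_0]$ and $\bz=\bx_\tau-\bar\bmm$. Let $\mathcal N$ be an $\eps$-net of the unit ball of $\|\cdot\|_N$, with $|\mathcal N|\le(3/\eps)^N$. Replace $\hat\bmm$ by a nearest point of $\mathcal N$. This can only increase $S_N(\bx_\tau\mid\hat\bmm)$, and now $\|\hat\bmm-\bar\bmm\|_N\le3\eps$ with probability tending to one.

By \eqref{eq:mart}, given $(H,\bx_0,\hat\bmm)$ the vector $\bz$ is centered, with covariance at most $2\tau e^{2CM_N\tau}\bm I$. Put $k=\lceil\eps^{-1/2}\rceil$. Draw $k$ independent copies of $(\bx_0,\bx_\tau)$ from their conditional law given $(H,\hat\bmm)$, and call the endpoints $\bx^1,\dots,\bx^k$. The covariance bound gives $\ip{\bz^i}{\bar\bmm^i}_N\to0$, and $\ip{\bz^i}{\bz^j}_N\to0$ for $i\ne j$. Hence $(\bx^1,\dots,\bx^k)\in\mathcal A_{\hat\bmm}$ with probability tending to one, where $\mathcal A_{\by}\subset\Sph(1)^k$ is defined by
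\[
\big|\|\by\|_N^2-q\big|\le C\eps,\qquad|\ip{\bx^i-\by}\by_N|\le C\eps,\qquad|\ip{\bx^i-\by}{\bx^j-\by}_N|\le C\eps\quad(i\ne j).
\]

For deterministic $\by$, let $H_{\by}(\bx)=H(\bx)-H(\by)-\nabla H(\by)\cdot(\bx-\by)$. Its covariance is $N$ times a polynomial in the normalized inner products. When $\|\by\|_N^2=q$ and $\bx-\by$, $\bx'-\by$ are orthogonal to $\by$, the covariance equals $N\xi_q(\ip{\bx-\by}{\bx'-\by}_N)$. So on $\mathcal A_{\by}$,
\[
\mathrm{Var}\Big(\sum_iH_{\by}(\bx^i)\Big)\le Nk\big(\xi_q(1-q)+Ck\eps\big).
\]
The volume of a spherical cap gives $\sigma_1^{\otimes k}(\mathcal A_{\by})\le\exp\{Nk(\frac12\log(1-q)+C\eps)\}$ for large $N$.

Put $\Theta=\frac{\beta^2}2\xi_q(1-q)+\frac12\log(1-q)$. Define $\psi_{\by}=\beta\sum_iH_{\by}(\bx^i)$ on $\mathcal A_{\by}$, and $\psi_{\by}=Nk\Theta$ elsewhere. By the last two bounds and Jensen's inequality,
\[
\E\log\sum_{\by\in\mathcal N}\int e^{\psi_{\by}}\,\de\sigma_1^{\otimes k}\le Nk(\Theta+Ck\eps)+N\log(3/\eps)+\log2 .
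\]
Apply the Gibbs variational inequality to $\psi_{\hat\bmm}$ and the product measure $\Law(\bx_\tau\mid H,\hat\bmm)^{\otimes k}$, and take expectations. The complement of $\mathcal A_{\hat\bmm}$ contributes $o(N)$, by \eqref{eq:smooth}. Dividing by $Nk$,
\[
\frac\beta N\E H_{\hat\bmm}(\bx_\tau)+S_N(\bx_\tau\mid\hat\bmm)\le\Theta+Ck\eps+\frac{\log(3/\eps)}k+o(1)\le\Theta+C\eps^{1/3}+o(1).
\]
By \eqref{eq:smooth}, replacing $\hat\bmm$ by $\bar\bmm$ in the first term costs $O(\eps)+o(1)$. Finally $\E[\nabla H(\bar\bmm)\cdot\bz]=0$, so $\E H_{\bar\bmm}(\bx_\tau)/N\to h(x_\tau)-h(m_\tau)$. \qed

\end{document}
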